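\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathcal W}
\newcommand{\ia}{\mathfrak a}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Classification of irreducible modules of simple\\
$\W_N$ algebras at all non-critical levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the irreducible modules of the simple $\W_N$ algebra for
every $N$ and every non-critical level. Their highest weights are the
zeros of explicit products of linear forms. For $N=3$ and $c=-2$ this is
Wang's rational curve. We embed the simple algebra in a tensor product
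of minimal models and free bosons, and determine exactly when this
realization produces all the highest weights. In contrast with the case
$c=-2$, we show that the Zhu algebra need not be reduced.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The universal $\W_N$ algebra $\W^k(sl_N)$, $k\neq -N$, has an
irreducible module with any prescribed highest weight. When it is not
simple, only some of these modules descend to the simple quotient
$\W_k(sl_N)$, and one would like to know which. As usual in Zhu's theory
\cite{Z}, all modules in this paper are $\Z_+$-graded.

Wang \cite{W} solved this problem for $N=3$ and $c=-2$, that is, for
$k+3=2/3$. The highest weights $(h,w)$ form the curve
$w^2=\frac19h^2(8h+1)$, they all come from a free boson, and the Zhu
algebra is the coordinate ring of the curve. Adamovi\'c \cite{Ad}
extended this to the singlet algebras. For $k+N=p/q$ with coprime
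$p,q\ge N$, the classification was conjectured by Frenkel, Kac and
Wakimoto \cite{FKW} and proved by Arakawa \cite{A2}.

The remaining non-generic levels are those with $\min(p,q)<N$. For $N=3$
the associated varieties at these levels were found by Jiang and Song
\cite{JS}. For affine vertex algebras, Shan, Yan and Zhao \cite{SYZ}
conjectured descriptions of the associated varieties, and of the modules
in terms of Kazhdan--Lusztig cells. The associated varieties and maximal
ideals in affine type $A$ are the subject of the preprints \cite{P1,P2}.
We know of no classification of $\W_k(sl_N)$-modules in the literature
at these levels, apart from special cases such as Wang's.

In this paper we treat all $N$ and all $k\ne-N$. If $k+N$ is not a
positive rational number, then $\W^k(sl_N)$ is simple. Otherwise, by
Feigin--Frenkel duality, we may write
\[
 k+N=p/q,\quad p\le q \text{ coprime},\qquad N=dp+r,\quad 0\le r<p .
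\]
Highest weights are labelled by $t=(t_1,\dots,t_N)\in\C^N$, up to
permutation and common translation of the coordinates. For
$S\subset\{1,\dots,N\}$ put
\[
 K(x)=\prod_{a=1}^{p-1}\prod_{b=1}^{q-1}(x-qa+pb),\qquad
 K_S(t)=\prod_{i,j\in S,\ i<j}K(t_i-t_j).
\]
We prove (Theorem \ref{main}) that $t$ is the highest weight of an
irreducible $\W_k(sl_N)$-module if and only if
\begin{equation}\label{eqs}
\begin{aligned}
 K_S(t)&=0 &&\text{for all $S$ of size $d+2$},\\
 K_{S_0}(t)\cdots K_{S_r}(t)&=0
   &&\text{for all disjoint $S_0,\dots,S_r$ of size $d+1$}.
\end{aligned}
\end{equation}
For $(N,p,q)=(3,2,3)$ this is the single equation
$\prod_{i<j}((t_i-t_j)^2-1)=0$, which defines Wang's curve.

The free boson realization also generalizes. The simple algebra embeds
in a tensor product of $d$ minimal models of $\W_p$, one minimal model
of $\W_r$, and free bosons. The other two features of the case $c=-2$
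can fail. The top levels of modules over this tensor product give all
solutions of (\ref{eqs}) if and only if $d=0$ or $r\in\{0,1,p-1\}$
(Theorem \ref{exotic}). Moreover the Zhu algebra has nonzero nilpotent
elements whenever $d\ge1$, $3\le r\le p-2$ and $q\ge p+4$ (Theorem
\ref{nonred}). Thus we determine the Zhu algebra up to its nilradical,
and we do not compute the nilradical.

Here is the plan of the proof. We attach to $t$ a graph and its
Greene--Kleitman partition $\nu(t)$, and show that the annihilator of
the irreducible module $L(t)$ depends only on $\nu(t)$. The main tool is
an identity for trace functions, obtained by carrying a screened vertex
operator \cite{DF} once around a torus. This is a version of the loop
operator of Verlinde \cite{V,DGOT}. Together with the character formula
of \cite{A1,KT} and results of Lusztig and Shi, it shows that
annihilators are constant on left cells, as in the Joseph--Vogan theory
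of primitive ideals. Passing to Zariski closures reduces everything to
tensor products of minimal models, which we compare by the growth of
their characters. The partition that survives, $(p^d,r)$, is the one
appearing in \cite{SYZ}. We use Arakawa's classification for $N\le p$,
but nothing about modules over simple affine vertex algebras at
non-admissible levels.

Section \ref{s1} recalls $\W_N$ algebras, Zhu's algebra and trace
functions. In Section \ref{s2} we construct modules from minimal models.
The trace identity is proved in Section \ref{s3} and the classification
in Section \ref{s4}. Section \ref{s5} deals with exceptional modules and
nilpotent elements.

\section{$\W_N$ algebras and Zhu's algebra}\label{s1}

Put $\kappa=k+N\neq0$. Let $\pi$ be the Heisenberg vertex algebra
generated by $b_i=\partial\varphi_i$, $1\le i\le N$, with
$b_i(z)b_j(w)\sim\delta_{ij}(z-w)^{-2}$. Let $V=V_N\subset\pi$ be the
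subalgebra generated by the coefficients of
\begin{equation}\label{miura}
 (\alpha_0\partial+b_1)\cdots(\alpha_0\partial+b_N),\qquad
 \alpha_0=\kappa^{-1/2}-\kappa^{1/2}.
\end{equation}
We recall some standard facts \cite{FB,A3}. The algebra $V$ is the
tensor product of $\W^k(sl_N)$ and a free boson. For every $\kappa$ it
is freely generated by fields $W^{(i)}$ of weights $i=1,\dots,N$. Its
isomorphism class is unchanged by $\kappa\mapsto1/\kappa$. For generic
$\kappa$ it is the common kernel of the operators
\[
 Q_i=\operatorname{Res}_z e^{(\varphi_i-\varphi_{i+1})/\sqrt\kappa}(z),
 \qquad 1\le i<N .
\]
Let $I$ be the maximal ideal of $V$ and put $\overline V_N=V/I$. This is
the tensor product of $\W_k(sl_N)$ and a free boson, so it suffices to
study $\overline V_N$.

Let $o(v)$ be the weight-preserving mode of $v$, and let $R$ be the
operator implementing the change of coordinate $z\mapsto e^z-1$. It is
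invertible and preserves every ideal of $V$. Zhu's trace function of a
module $M$ is
\[
 Z_M(v)=\operatorname{tr}_M\, o(Rv)\,e^{-\beta(L_0-c/24)} .
\]
It depends only on the composition factors of $M$.

For $\lambda\in\C^N$, let $\pi_\lambda$ be the Fock module on which
$o(Rb_i)$ acts by $\lambda_i$. Write $Z_\lambda=Z_{\pi_\lambda}$ and
$|\lambda|^2=\sum\lambda_i^2$. Wick's theorem on the torus \cite{MT}
gives
\begin{equation}\label{wick1}
 Z_\lambda(v)=P_v(\lambda)\,e^{-\beta|\lambda|^2/2}\,\eta^{-N}.
\end{equation}
Here $\eta$ is Dedekind's function, and $P_v$ is the differential
polynomial obtained from $v\in\pi$ by summing over self-contractions. In
(\ref{wick1}) it is evaluated on constant functions. Its coefficients
are polynomials in the Eisenstein series $E_2,E_4,E_6$.

The action on the top levels of the $\pi_\lambda$ identifies the Zhu
algebra $A(V)$ with $\C[\lambda]^{S_N}$. So the irreducible $V$-modules
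are the $L(\lambda)$, $\lambda\in\C^N/S_N$. An ideal $\ia$ annihilates
$L(\lambda)$ exactly when its image $[\ia]\subset A(V)$ vanishes at
$\lambda$, and $A(V/\ia)=A(V)/[\ia]$.

The module $\pi_\lambda$ has the same composition factors as the Verma
module of highest weight $\lambda$. Indeed the two are isomorphic for
generic $\lambda$, and traces on each level are polynomial in $\lambda$.
These composition factors are governed by the following theorem of
Arakawa \cite{A1}, in which we suppress the extra free boson.

\begin{theorem}\label{arakawa}
There is an exact functor from the category $\mathcal O$ of
$\widehat{sl}_N$ at level $k$ to $\W^k(sl_N)$-modules with the following
properties. If $\bar\Lambda+\rho=\sqrt\kappa\,\lambda$, it sends the
Verma module of highest weight $\Lambda$ to that of highest weight
$\lambda$. It sends the irreducible quotient to $L(\lambda)$ if
$\bar\Lambda$ is antidominant, and to $0$ otherwise.
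\end{theorem}

Conventions differ by an overall sign of $\lambda$, which affects
nothing below.

\begin{lemma}\label{indep}
Let $\ia$ be an ideal of $V$. Let $\sum m_\lambda Z_{L(\lambda)}$ be a
sum over distinct irreducible modules, with only finitely many terms
having $\operatorname{Re}|\lambda|^2$ below any given bound. If it
vanishes on $\ia$, then $\ia$ annihilates every $L(\lambda)$ with
$m_\lambda\ne0$.
\end{lemma}
\begin{proof}
Discard the modules annihilated by $\ia$. If any terms remain, choose a
value $h$ of $|\lambda|^2$ among them with least real part. The
coefficient of $e^{-\beta(h/2-N/24)}$ gives
$\sum_{|\lambda|^2=h}m_\lambda f(\lambda)=0$ for all $f\in[\ia]$. The
ideal $[\ia]$ vanishes at none of these finitely many points, so its
elements take arbitrary values there. This is a contradiction.
\end{proof}

\begin{proposition}\label{generic}
If $\kappa\notin\Q_{>0}$ or $\kappa=1$, then $V$ is simple.
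\end{proposition}
\begin{proof}
For $\kappa=1$ see \cite{FKRW}. If $\kappa\notin\Q_{>0}$, affine Verma
modules have finite length and contain irreducible Verma modules. By
Theorem \ref{arakawa} the same holds for $V$, and the trace function of
$V/I=L(\lambda^0)$ is a finite sum
$Z_{\lambda^0}+\sum c_\lambda Z_\lambda$ with
$|\lambda|^2-|\lambda^0|^2\in2\Z_{>0}$.

This sum vanishes on $I$. Since $e^{-\beta}$ is transcendental over
$\C(E_2,E_4,E_6)$ \cite{Ma}, formula (\ref{wick1}) shows that
$Z_{\lambda^0}$ itself vanishes on $I$. By Lemma \ref{indep}, $I$
annihilates all composition factors of $\pi_{\lambda^0}$. One of them is
an irreducible Verma module, hence a Fock module. Fock modules are
faithful because $\pi$ is simple, so $I=0$.
\end{proof}

For a graded space $M=\bigoplus_{n\ge0}M_n$ define its growth by
\[
 g(M)=\limsup_{\beta\to0^+}\frac{6\beta}{\pi^2}
      \log\sum_n\dim M_n\,e^{-\beta n}.
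\]

\begin{lemma}\label{growth}
If $\ia$ annihilates $L(\lambda)$, then $g(L(\lambda))\le g(V/\ia)$.
\end{lemma}
\begin{proof}
Filter $V$ and $L=L(\lambda)$ by giving every mode of $W^{(i)}$ the
degree $i$. Commutators lower the degree. Hence $\operatorname{gr}V$ is
the polynomial ring in the $W^{(i)}_{-n}$ with $n\ge i$, and
$\operatorname{gr}L$ is a quotient of the polynomial ring in the
$W^{(i)}_{-n}$ with $n\ge1$.

The symbol of an element of $\ia$ is a differential polynomial that
vanishes in $\operatorname{gr}L$ on the series
$\sum_{n\ge1}W^{(i)}_{-n}z^{n-i}$. So the quotient of
$\operatorname{gr}L$ by the finitely many variables with $n<i$ is a
quotient of $\operatorname{gr}(V/\ia)$. The character of $L$ is
therefore bounded by that of $V/\ia$ times
$\prod_{1\le n<i\le N}(1-e^{-\beta n})^{-1}$. This factor does not
affect the growth.
\end{proof}

\section{Modules constructed from minimal models}\label{s2}

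By Proposition \ref{generic} and the symmetry $\kappa\mapsto1/\kappa$,
we may assume from now on that $\kappa=p/q$ with coprime $1\le p<q$. We
label modules by $t=\sqrt{pq}\,\lambda$ and write $\pi_t$, $L(t)$,
$Z_t$.

A \emph{class} of $t$ is an equivalence class of indices under the
relation $t_i-t_j\in\Z$. After fixing a base point $s$ for a class, we
write its coordinates as
\[
 t_i=s+qa_i-pb_i,\qquad (a_i,b_i)\in\Z^2/\Z(p,q).
\]
We picture the class as a periodic multiset of points of $\Z^2$, the
point $(a,b)$ lying in \emph{column} $a$ and \emph{row} $b$.

Let $G(t)$ be the graph on $\{1,\dots,N\}$ in which $i$ and $j$ are
adjacent when $K(t_i-t_j)=0$. This is a symmetric condition, as one sees
from $(a,b)\mapsto(p-a,q-b)$. Every integer is uniquely of the form
$qa-pb$ with $0\le a<p$. This gives the following two descriptions.

\begin{enumerate}
\item[1)] Two indices in one class are non-adjacent if and only if
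$|t_i-t_j|\in p\Z_++q\Z_+$. So a subset of a class is independent if and
only if its points have representatives that can be ordered with $a$
weakly increasing and $b$ weakly decreasing.
\item[2)] A subset is a clique if and only if it lies in one class and
its points have representatives with
\begin{equation}\label{clique}
 a_1<\dots<a_m<a_1+p,\qquad b_1<\dots<b_m<b_1+q .
\end{equation}
In particular $m\le p$.
\end{enumerate}

By 1), $G(t)$ is the incomparability graph of a partial order: use the
semigroup $p\Z_++q\Z_+$ within a class, break ties arbitrarily, and
order the classes linearly. By Greene's theorem \cite{G} there is
therefore a partition $\nu(t)$ of $N$ such that $\nu_1+\dots+\nu_j$ is
the largest size of a union of $j$ cliques. The conjugate partition
$\nu'(t)$ has the same property for independent sets. All parts of
$\nu(t)$ are at most $p$, and $\nu(t)$ is the union of the partitions of
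the classes.

The cliques are the highest weights of the minimal models. More
precisely, we have the following theorem \cite{FKW,A1,A2}.

\begin{theorem}\label{minimal}
Let $m\le p$. The irreducible $\overline V_m$-modules are the $L(t)$,
$t\in\C^m$, for which $G(t)$ is complete. Extend (\ref{clique})
periodically to a sequence $(a_i,b_i)_{i\in\Z}$. Then
\begin{equation}\label{char}
 [L(t)]=\sum_w\sgn(w)\,[\pi_{w\cdot t}],
\end{equation}
where $w$ runs over the affine symmetric group of period $m$, and
$w\cdot t$ has the points $(a_i,b_{w(i)})$. Moreover
$g(L(t))=m-(m^3-m)/pq$, and the upper limit defining $g$ is a limit.
\end{theorem}

The last assertion follows from (\ref{char}) by Poisson summation. The
leading term comes from the Weyl orbit of $\rho$, and its coefficient is
a product of two nonzero Weyl denominators.

The simple reflection $s_i$ raises the conformal weight by
$(a_{i+1}-a_i)(b_{i+1}-b_i)$. Applying the same computation along a
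reduced word, we see that $w$ raises it by at least the length of $w$.

Let $\nu$ be a partition of $N$ with parts at most $p$. Grouping the
factors of (\ref{miura}) gives a homomorphism
\[
 V_N\subset\bigotimes_jV_{\nu_j}\longrightarrow
 U_\nu:=\bigotimes_j\overline V_{\nu_j}.
\]
Denote its kernel by $I_\nu$. Suppose we are given a weight $t$ and a
decomposition of $G(t)$ into cliques of sizes $\nu_j$. Let $F(t)$ be the
corresponding irreducible $U_\nu$-module, regarded as a $V_N$-module.
(The labels of Fock modules for $V_N$ and for the tensor factors differ
by a translation of each block. We use the labels for $V_N$.)

\begin{proposition}\label{F}
The module $F(t)$ has $L(t)$ as a composition factor, and $[F(t)]$ is
the product of the sums (\ref{char}) for the cliques. Moreover
\[
 \Ann F(t)=I_\nu,\qquad
 g(F(t))=g(U_\nu)=N-\frac1{pq}\sum_j(\nu_j^3-\nu_j).
\]
\end{proposition}
\begin{proof}
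The top level of $F(t)$ has highest weight $t$. The algebra $U_\nu$ is
simple, so it acts faithfully on $F(t)$. The rest is Theorem
\ref{minimal}.
\end{proof}

\section{Translation of highest weights}\label{s3}

By Theorem \ref{arakawa} and the linkage principle, the composition
factors of $\pi_t$ have highest weights in $t+\Z^N$. Formal sums of the
$[\pi_{t'}]$, $t'\in t+\Z^N$, are thus the same as formal sums of the
$[L(t')]$. Define two operators on such sums by
\[
 \Theta_\pm[\pi_t]=\sum_{i=1}^N[\pi_{t\pm p\eps_i}],
\]
where $\eps_1,\dots,\eps_N$ is the standard basis. The goal of this
section is the following statement.

\begin{proposition}\label{verlinde}
If $[L(t')]$ occurs in $\Theta_+[L(t)]$ or in $\Theta_-[L(t)]$, then
$\Ann L(t)\subset\Ann L(t')$.
\end{proposition}

We need two lemmas. Let $\varphi_i^-(u)=\sum_{n>0}b_{i,-n}u^n/n$. For
$u=(u_0,\dots,u_N)$ with $u_0=0$, put $\ell_i=u_i-u_{i-1}$ and
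\[
 \psi(u)=\exp\Big(\sqrt\kappa\sum_{i=1}^N
 \big(\varphi_i^-(u_{i-1})-\varphi_i^-(u_i)\big)\Big)|0\rangle .
\]
Its component $\psi_n(u)\in\pi$ of weight $n$ is a homogeneous
polynomial of degree $n$ in $u$. Let $\Delta_w$ be the simplex
$\ell_i\ge0$, $\sum\ell_i=w$.

\begin{lemma}\label{inV}
For $0<\kappa<1$, the vectors
$\Psi_n=\int_{\Delta_1}\prod_i\ell_i^{-\kappa}\,\psi_n(u)\,
du_1\cdots du_{N-1}$ lie in $V$.
\end{lemma}
\begin{proof}
We have
\[
 e^{(\varphi_i-\varphi_{i+1})/\sqrt\kappa}(z)\,\psi(u)
 =\frac{(z-u_{i-1})(z-u_{i+1})}{(z-u_i)^2}\,X(z,u),
\]
where $X$ is the normally ordered product. Put $X=X(u_i,u)$ and
$\gamma=\partial(\varphi^-_i-\varphi^-_{i+1})(u_i)/\sqrt\kappa$. Then
\[
 Q_i\psi=(\ell_i-\ell_{i+1}-\ell_i\ell_{i+1}\gamma)X,\qquad
 \partial_{u_i}X=(1-\kappa)\gamma X .
\]
Hence
\[
 (\ell_i\ell_{i+1})^{-\kappa}Q_i\psi
 =\frac1{\kappa-1}\,\partial_{u_i}
   \big((\ell_i\ell_{i+1})^{1-\kappa}X\big).
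\]
The boundary terms vanish, so $Q_i\Psi_n=0$. This proves the lemma for
generic $\kappa$. The vector $\Psi_n$ depends continuously on $\kappa$.
So does the weight $n$ subspace of $V$, which has constant dimension.
The lemma follows for all $\kappa\in(0,1)$.
\end{proof}

\begin{lemma}\label{vertex}
Let $0<\kappa<1$, and let $h$ be smooth near the set $\ell_i\ge0$,
$\sum\ell_i\le\beta$. If
$\int_{\Delta_w}\prod_i\big(\ell_i(\beta-\ell_i)\big)^{-\kappa}h=0$ for
all $0<w<\beta$, then $\sum_ih(\beta\eps_i)=0$.
\end{lemma}
\begin{proof}
Rescale so that $\beta=1$ and substitute $\ell=wx$. Then
\[
 \int_{\Delta_1}\prod_ix_i^{-\kappa}\prod_i(1-wx_i)^{-\kappa}\,
 h(wx)\,dx=0 .
\]
Differentiate $N$ times in $w$, multiply by
$(1-w)^{N+\kappa-(N-1)(1-\kappa)}$, and let $w\to1$. The region away
from the vertices contributes $0$. Near the $i$-th vertex, substitute
$x_j=(1-w)y_j$ for $j\ne i$. Only the term in which all derivatives fall
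on $(1-wx_i)^{-\kappa}$ survives. By dominated convergence it tends to
\[
 h(\eps_i)\;\kappa(\kappa+1)\cdots(\kappa+N-1)
 \int_{\mathbb R_+^{N-1}}\prod_jy_j^{-\kappa}
 \Big(1+\sum_jy_j\Big)^{-\kappa-N}dy .
\]
The coefficient of $h(\eps_i)$ is finite, positive and independent
of $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{verlinde}]
Let $\ia=\Ann L(t)$ and $v\in\ia$. We return to the labels $\lambda$ and
write $[L(t)]=\sum c_\lambda[\pi_\lambda]$.

We first check convergence. A Fock module has at most $C^n$ composition
factors starting at level $n$, for a constant $C$. Inverting a
unitriangular matrix, we find that $\sum|c_\lambda|\le(2C)^n$, where the
sum is over the $\lambda$ at level $n$ above $t$. These $\lambda$ have
size $O(1+\sqrt n)$. So for large real $\beta$ all the sums below
converge absolutely and locally uniformly.

Put
\[
 E(z)=2\sinh\frac z2\prod_{n\ge1}
 \frac{(1-e^{z-n\beta})(1-e^{-z-n\beta})}{(1-e^{-n\beta})^2},
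 \qquad \zeta=E'/E .
\]
The function $E$ is positive on $(0,\beta)$ and has simple zeros at both
ends, and $\zeta(z+\beta)=\zeta(z)+1$. By Wick's theorem \cite{MT},
$Z_\lambda(Y(v,z)\psi(u))$ is the expansion of
\begin{equation}\label{wick2}
 \Gamma_\lambda(z,u)=\eta^{-N}e^{-\beta|\lambda|^2/2}
 \prod_i\Big(\frac{E(\ell_i)}{\ell_i}\Big)^{-\kappa}
 e^{-\sqrt\kappa\lambda_i\ell_i}\cdot P_v(f_1,\dots,f_N)(z),
\end{equation}
where
$f_i(z)=\lambda_i+\sqrt\kappa\,(\zeta(z-u_{i-1})-\zeta(z-u_i))$.
Consider
\[
 H(z,w)=\int_{\Delta_w}\prod_i\ell_i^{-\kappa}
        \sum_\lambda c_\lambda\Gamma_\lambda(z,u).
\]
For small $w$ this is $w^{N(1-\kappa)-1}$ times a power series in $w$.
The $n$-th coefficient is a meromorphic function of $z$ with Laurent
expansion $Z_{L(t)}(Y(v,z)\Psi_n)$. It vanishes, because the
coefficients of $Y(v,z)\Psi_n$ lie in $\ia$ by Lemma \ref{inV}.

Now fix $z$ with $e^z=-1$. Then $H(z,w)$ is real analytic on
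$0<w<\beta$, so it vanishes there. It has the form required in Lemma
\ref{vertex}, with
$h=\prod_i(\beta-\ell_i)^\kappa\sum c_\lambda\Gamma_\lambda$.

At the vertex $\ell=\beta\eps_i$ we have $u_0=\dots=u_{i-1}=0$ and
$u_i=\dots=u_N=\beta$. So $(f_1,\dots,f_N)$ is the constant
$\lambda+\sqrt\kappa\eps_i$. The exponentials in (\ref{wick2}) combine
to $e^{\beta\kappa/2}e^{-\beta|\lambda+\sqrt\kappa\eps_i|^2/2}$. Hence
$h(\beta\eps_i)$ equals
$\sum c_\lambda Z_{\lambda+\sqrt\kappa\eps_i}(v)$ times a nonzero
constant independent of $i$. Lemma \ref{vertex} gives
\[
 \sum_\lambda c_\lambda\sum_iZ_{\lambda+\sqrt\kappa\eps_i}(v)=0 .
\]
This holds for all large $\beta$. The exponents of $e^{-\beta}$ lie in
finitely many cosets of $\Z$, so it holds as an identity of formal
series.

Since $\sqrt{pq}\sqrt\kappa=p$, the trace function of $\Theta_+[L(t)]$
vanishes on $\ia$, and Lemma \ref{indep} applies. Replacing $u$ by $-u$
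gives the statement for $\Theta_-$.
\end{proof}

\section{Classification of irreducible modules of $\W_k(sl_N)$}
\label{s4}

We will prove that $\Ann L(t)=I_{\nu(t)}$ in a sequence of lemmas. First
we put the known character formula into a convenient form.

A class of size $n$ determines a matrix $A=(A_{ba})_{b,a\in\Z}$, where
$A_{ba}$ is the multiplicity of the point $(a,b)$. Number its points by
the integers in two ways. The first numbering goes by increasing column,
and within a column by decreasing row. The second goes by increasing
row, and within a row by decreasing column. Coincident points are taken
in opposite orders in the two numberings. The positive integers are
assigned to the positive columns, respectively rows.

The map $w_A$ from first numbers to second numbers is a permutation of
$\Z$ with $w_A(i+n)=w_A(i)+n$. For fixed row and column sums,
$A\mapsto w_A$ is a bijection onto the longest double coset
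representatives for the two corresponding Young subgroups of the
extended affine symmetric group. Two such elements lie in the same coset
of the affine symmetric group exactly when the sums $\sum t_i$ over the
class agree. We transport Kazhdan--Lusztig polynomials and cells to each
coset by right multiplication by an element of length zero.

In Theorem \ref{arakawa} we have $\bar\Lambda+\rho=t/q$. The integral
Weyl group of $\Lambda$ is the product of the affine symmetric groups of
the classes. The stabilizer of the weight corresponds to the columns,
and the finite integral Weyl group corresponds to the rows. So the
character formula of Kashiwara and Tanisaki \cite{KT} and Theorem
\ref{arakawa} give
\begin{equation}\label{KL}
 [\pi_t:L(t')]=\prod_{\text{classes}}P_{w_A,w_{A'}}(1).
\end{equation}
The multiplicity is zero unless the matrices $A$ of $t$ and $A'$ of $t'$
have the same row sums, column sums and cosets.

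For an affine permutation $w$, define a partition $\sigma(w)$ as
follows: $\sigma_1+\dots+\sigma_j$ is the largest number of residues
modulo $n$ covered by $j$ decreasing subsequences of $w$. By description
1) in Section \ref{s2}, $\sigma(w_A)$ is the conjugate of the partition
$\nu$ of the class. We use the following known results.

\begin{enumerate}
\item[(a)] The partition $\sigma$ is constant on two-sided cells
\cite{L1,S}. Right descent sets are constant on left cells, and left
descent sets on right cells.

\item[(b)] If $\sigma(w)\ne(1^n)$, the intersection of the left and
right cells of $w$ is infinite \cite{S,CPY}. (In the affine
Robinson--Schensted correspondence $w\mapsto(P,Q,\rho)$, fix $P$, $Q$
and $\sum\rho_i$, and vary $\rho$.)

\item[(c)] If $w\sim_Lw'$, there is $y$ with $y\sim_Rw$ and
$y\sim_Lw'^{-1}$ such that the Kazhdan--Lusztig basis element $C_w$
occurs in $C_yC_{w'}$ \cite[Ch.~14, 15, 18]{L3}.

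\item[(d)] Matrices with $D_{b+q,a+q}=D_{ba}$ and $n$ points per period
index a standard basis $[D]$ and a canonical basis $\{D\}$ of the affine
Schur algebra \cite{L2,Mc}. The structure constants of the canonical
basis lie in $\Z_+[v,v^{-1}]$. For composable matrices they are those of
the elements $C_{w_D}$, up to a common nonzero factor. The subalgebra
generated by the idempotents and the Chevalley generators $E_b,F_b$
contains $\{D\}$ if each diagonal of $D$ other than the main one has a
zero entry. At $v=1$,
\[
 \{A\}=\sum_{B}P_{w_B,w_A}(1)[B],\qquad
 F_b[A]=\sum_{a:\,A_{ba}>0}(A_{b+1,a}+1)[A^{(a)}],
\]
where $A^{(a)}$ is obtained by moving a point from $(a,b)$ to $(a,b+1)$.
The formula for $E_b$ has the two rows interchanged.
\end{enumerate}

We regard the matrix of a class as a matrix as in (d) by inserting $q-p$
zero columns in each period.

\begin{lemma}\label{cell}
Suppose that $t$ and $t'$ differ only in one class, where their matrices
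$A$ and $A'$ have the same row and column sums. If $w_A$ and $w_{A'}$
lie in the same coset and the same left cell, then
$\Ann L(t)=\Ann L(t')$.
\end{lemma}
\begin{proof}
Take $y$ as in (c). By (a), its descent sets show that $y=w_D$, where
the row sums and the column sums of $D$ both equal the row sums of $A$.
Thus $\{A\}$ occurs in $\{D\}\{A'\}$.

The partition $\sigma(y)=\sigma(w_A)$ has at most $p$ parts, since
cliques have size at most $p$. A diagonal of $D$ with no zero entry
would give $q$ residues, no two of which lie on a common decreasing
subsequence. Then $\sigma(y)$ would have at least $q>p$ parts. So there
is no such diagonal, and $\{D\}$ lies in the subalgebra of (d).

It follows that there is a chain $A'=A_0,A_1,\dots,A_m=A$ such that
$\{A_{i+1}\}$ occurs in some $E_b\{A_i\}$ or $F_b\{A_i\}$. By positivity
this remains true at $v=1$.

Regard the classes of Fock modules as the basis dual to the $[A]$. By
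(\ref{KL}), the classes of irreducible modules are then dual to the
$\{A\}$. The operator $\Theta_+$ is a sum of terms indexed by a class
and a residue $b$ modulo $q$. Such a term moves a point from row $b+1$
to row $b$, with coefficient the multiplicity of that point. It is
therefore the transpose of $F_b$. Different terms produce different row
sums, so they cannot cancel. The same holds for $\Theta_-$ and $E_b$.

Hence the irreducible module with matrix $A_i$ occurs in $\Theta_+$ or
$\Theta_-$ of the one with matrix $A_{i+1}$. Proposition \ref{verlinde}
gives $\Ann L(t)\subset\Ann L(t')$. The opposite inclusion follows by
symmetry.
\end{proof}

\begin{lemma}\label{split}
If some class of $t$ is not a clique, then there is $t'$ with more
classes than $t$ such that $\nu(t')=\nu(t)$ and $\Ann L(t')=\Ann L(t)$.
\end{lemma}
\begin{proof}
Put $\ia=\Ann L(t)$ and apply (b) to that class. By (a), the elements
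obtained are longest double coset representatives and have the same
partition. With Lemma \ref{cell}, we get an infinite set
$\Sigma\subset t+\Z^N$ of weights with annihilator $\ia$, partition
$\nu(t)$, and the same sum of coordinates as $t$ on each class.

The Zariski closure of $\Sigma$ has an irreducible component $Y$ of
positive dimension, and $\Sigma\cap Y$ is dense in $Y$. Let $t'$ be a
very general point of $Y$, that is, a point outside a suitable countable
union of proper closed subsets.

Then $t'_i-t'_j$ is an integer only if the function $y_i-y_j$ is
constant on $Y$. So the classes of $t'$ refine those of $t$. The
refinement is proper, because the class sums are constant on $Y$ and
$\dim Y>0$.

The graph $G(y)$ equals $G(t')$ on a dense open subset of $Y$, and this
subset meets $\Sigma$. Hence $\nu(t')=\nu(t)$.

Finally, $v$ annihilates $L(y)$ exactly when every product of modes
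containing a mode of $v$ has zero matrix element on the highest weight
vector. These matrix elements are polynomial in $y$. So the weight $n$
part of $\Ann L(y)$ is the kernel of a matrix polynomial in $y$. The
kernel equals $\ia_n$ on a dense subset of $Y$. It therefore contains
$\ia_n$ everywhere on $Y$, and equals $\ia_n$ wherever the rank is
maximal. Thus $\Ann L(t')=\ia$.
\end{proof}

\begin{lemma}\label{ann}
For every $t\in\C^N$ we have $\Ann L(t)=I_{\nu(t)}$.
\end{lemma}
\begin{proof}
By repeated use of Lemma \ref{split}, we may assume that every class is
a clique. The sizes of the classes are then the parts of $\nu(t)$. Since
(\ref{KL}) is a product over the classes, $[L(t)]$ is the product of the
sums (\ref{char}). So $L(t)=F(t)$, and Proposition \ref{F} applies.
\end{proof}

We can now prove the classification theorem. Together with Proposition
\ref{generic}, it covers every non-critical level.

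\begin{theorem}\label{main}
Let $k+N=p/q$ with coprime $1\le p<q$. Write $N=dp+r$ with $0\le r<p$,
and let $\mu=(p^d,r)$. Then $I=I_\mu$, so that $\overline V_N$ embeds in
$\overline V_p^{\otimes d}\otimes\overline V_r$. The following
conditions on $t$ are equivalent.
\begin{enumerate}
\item[1)] $L(t)$ is a module over $\overline V_N$, that is, $t$ is the
highest weight of an irreducible $\W_k(sl_N)$-module.
\item[2)] $\nu(t)=\mu$.
\item[3)] $G(t)$ contains $d$ disjoint cliques of size $p$, and its
vertices can be covered by $d+1$ cliques.
\item[4)] $t$ satisfies the equations (\ref{eqs}).
\end{enumerate}
In particular, the Zhu algebra of $\W_k(sl_N)$ modulo its nilradical is
the ring of symmetric polynomial functions on the solutions of
(\ref{eqs}) with $\sum t_i=0$.
\end{theorem}
\begin{proof}
Suppose that $I_\nu\supset I_\mu$, where $\nu$ has parts at most $p$.
Choose $t$ whose classes are cliques of sizes $\nu_j$. Then $L(t)=F(t)$
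is annihilated by $I_\mu$, and Lemma \ref{growth} gives
\[
 g(F(t))\le g(V/I_\mu)\le g(U_\mu).
\]
By Proposition \ref{F} this says that $\sum\nu_j^3\ge\sum\mu_j^3$. Since
$\mu$ dominates $\nu$ and $x^3$ is strictly convex on $x\ge0$, we get
$\nu=\mu$.

The maximal ideal $I$ is the annihilator of the irreducible module
$V/I$. By Lemma \ref{ann} it equals some $I_\nu$. It contains $I_\mu$,
so $I=I_\mu$. Condition 1) now reads $I_{\nu(t)}\supset I_\mu$, which is
equivalent to 2).

Condition 3) says that $\nu(t)$ has $d$ parts equal to $p$ and at most
$d+1$ parts in all. This is 2).

Finally, $K_S(t)\neq0$ exactly when $S$ is independent. So 4) says that
there is no independent set of size $d+2$, and that there are no $r+1$
disjoint ones of size $d+1$. If this holds, a union of $j$ independent
sets has at most $jd+\min(j,r)$ elements. Then $\nu'(t)$ is dominated by
$\mu'=((d+1)^r,d^{\,p-r})$, so $\nu(t)$ dominates $\mu$ and hence equals
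$\mu$. Conversely, 2) implies 4), because $\mu'_1\le d+1$ and
$\mu'_1+\dots+\mu'_{r+1}<(r+1)(d+1)$.
\end{proof}

\begin{remark}
Let $N=3$ and $p=2$. The highest weights form the $(q-1)/2$ rational
curves
\[
 t=(y+m/2,\ y-m/2,\ -2y),\qquad y\in\C,\quad m=1,3,\dots,q-2 .
\]
For $q=3$ put $y=\alpha-\frac12$. The conformal weight is
$(|t|^2-2)/12=\frac12\alpha(\alpha-1)$, and
$-t_1t_2t_3/6=\frac16\alpha(\alpha-1)(2\alpha-1)$. This is the
parametrization in \cite{W}.
\end{remark}

\section{Exceptional modules and the Zhu algebra}\label{s5}

Call a solution $t$ of (\ref{eqs}) \emph{exceptional} if $G(t)$ has no
decomposition into cliques of sizes $\mu_1,\mu_2,\dots$. Equivalently,
$t$ is not the highest weight of the top level of an irreducible
$U_\mu$-module. Our examples are built on a well-known pattern for which
Greene's partition is not attained by any single decomposition, that of
the permutation $236145$.

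\begin{lemma}\label{six}
Let $p\ge4$. Suppose that a class of size $p+r$ has partition $(p,r)$,
and that its points in columns $1$ to $4$ are exactly
\begin{equation}\label{pts}
 (1,1),\ (1,3),\ (2,2),\ (3,4),\ (4,3),\ (4,5).
\end{equation}
Then it is not a disjoint union of cliques of sizes $p$ and $r$. Every
sufficiently small perturbation of its coordinates that has partition
$(p,r)$ is a common translation.
\end{lemma}
\begin{proof}
A clique of size $p$ meets every column, so it contains $(2,2)$ and
$(3,4)$. It therefore contains neither $(1,3)$ nor $(4,3)$. These two
points are not adjacent, which proves the first claim.

The graph of a small perturbation is a subgraph of the original graph,
and the differences along its edges are unchanged. If it has partition
$(p,r)$, it is covered by two cliques and contains a clique of size $p$.
If it were disconnected, its components would be cliques of sizes $p$
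and $r$, contrary to the first claim. So it is connected, and all
differences are unchanged.
\end{proof}

\begin{theorem}\label{exotic}
Exceptional highest weights exist if and only if $d\ge1$ and
$2\le r\le p-2$.
\end{theorem}
\begin{proof}
We use condition 3) of Theorem \ref{main}. If $r\le1$, the $d$ cliques
of size $p$ leave out at most one vertex, so they give a decomposition.
If $d=0$ or $r=p-1$, a decomposition into $d+1$ cliques must have sizes
$\mu_j$.

In the remaining cases, take the class with the $p+r$ points
\[
 (1,1),\ (2,2),\ (1,3),\qquad (a,a+1)\ \ (3\le a\le p),\qquad
 (a,a-1)\ \ (4\le a\le r+2).
\]
The points $(1,1)$, $(2,2)$ and the $(a,a+1)$ form a clique of size $p$.
The class is covered by two cliques: one consists of $(1,1)$, $(2,2)$
and the $(a,a-1)$, and the other of $(1,3)$ and the $(a,a+1)$. So its
partition is $(p,r)$, and Lemma \ref{six} applies. Adding $d-1$ cliques
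of size $p$ in new classes gives an exceptional weight.
\end{proof}

The first example has $N=6$, $k+6=4/5$ and $c=-11/2$. The weight
$t=(-7,-1,0,1,2,8)$ gives an irreducible $\W_k(sl_6)$-module of
conformal weight $5/2$. It is an isolated point of a variety that also
contains curves.

\begin{theorem}\label{nonred}
If $d\ge1$, $3\le r\le p-2$ and $q\ge p+4$, then the Zhu algebra of
$\W_k(sl_N)$ is not reduced. This holds, for instance, for $N=8$ and
$k+8=5/9$.
\end{theorem}
\begin{proof}
For $v\in I$ write
\[
 Z_t(v)=e^{-\beta(|t|^2/2pq-N/24)}
 \big(f_0(t)+f_1(t)e^{-\beta}+\cdots\big).
\]
The $f_n$ are polynomials, and $f_0$ runs through $[I]$ as $v$ varies.
If $t$ is decomposed into cliques of sizes $\mu_j$, then
$Z_{F(t)}(v)=0$, because $I=I_\mu$. By (\ref{char}), the coefficient at
level one gives
\begin{equation}\label{level1}
 f_1(t)=\sum_{\delta\in D}f_0(t+\delta).
\end{equation}
Here $D$ has one vector $\delta$ for each pair of points
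$(a,b),(a+1,b+1)$ in the same clique, up to periodicity. Adding $\delta$
replaces this pair by $(a,b+1),(a+1,b)$. Translating one clique does not
change $D$. So we may differentiate (\ref{level1}) along the indicator
vector of any clique.

Consider the following two cliques, of sizes $p$ and $r$, in one class:
\[
\begin{array}{ll}
 (1,1),\ (2,2),\ (3,3),\ (4,x),\ (5,y), & (a,a+4)\quad(6\le a\le p);\\[2pt]
 (1,3),\ (4,x'),\ (5,y'), & (a,a+4)\quad(6\le a\le r+2).
\end{array}
\]
Here $\{x,x'\}=\{4,5\}$ and $\{y,y'\}=\{7,8\}$. They satisfy
(\ref{clique}) because $q\ge p+4$. Add $d-1$ cliques of size $p$ in new
classes. The four choices of $(x,y)$ give four decompositions of a
single weight $t$.

No pair contributing to $D$ involves column $5$, so $D$ does not depend
on $y$. The indicator vectors of the short clique for the two values of
$y$ differ by $\xi=\eps_{(5,8)}-\eps_{(5,7)}$. Subtracting the two
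derivatives of (\ref{level1}), we obtain, for each value of $x$,
\[
 \partial_\xi f_1(t)=\sum_{\delta\in D}\partial_\xi f_0(t+\delta).
\]
The set $D$ for $x=4$ consists of the set for $x=5$ and one more vector
$\delta^*$, which comes from the pair $(3,3),(4,4)$. Put
$t^*=t+\delta^*$. Subtracting the identities for the two values of $x$,
both here and in (\ref{level1}), gives
\begin{equation}\label{tangent}
 f(t^*)=\partial_\xi f(t^*)=0\qquad\text{for all } f\in[I].
\end{equation}

By Theorem \ref{main}, $\nu(t^*)=\mu$, so the distinguished class of
$t^*$ has partition $(p,r)$. Its points in columns $1$ to $4$ are
(\ref{pts}). Under a small perturbation, the partition of each class can
only decrease in the dominance order. Hence a nearby solution of
(\ref{eqs}) preserves all these partitions, and by Lemma \ref{six} it
translates the distinguished class as a whole.

So the function $\chi=t_{(5,8)}-t_{(5,7)}+p$ vanishes on the zero set of
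$[I]$ near $t^*$. It is a well-defined analytic function on $\C^N/S_N$
there, since each of these two coordinates occurs only once in $t^*$. If
$[I]$ were radical, it would generate the ideal of all analytic germs
vanishing on its zero set. Then (\ref{tangent}) would give
$\partial_\xi\chi=0$. But $\partial_\xi\chi=2$.

Thus $A(\overline V_N)$ is not reduced. It is a polynomial ring in one
variable over the Zhu algebra of $\W_k(sl_N)$, so the latter is not
reduced either.
\end{proof}

\begin{remark}
Adamovi\'c and Vukorepa \cite{AV} found a $C_2$-cofinite principal
$\W$-algebra of type $D_4$ whose Zhu algebra is not semisimple. The
algebras in Theorem \ref{nonred} are of a different kind, since they
have continuous families of irreducible modules.
\end{remark}

We end with two questions that this paper leaves open.
\begin{enumerate}
\item[1)] What are generators of the ideal $[I]$ itself? In particular,
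is the Zhu algebra reduced whenever there are no exceptional highest
weights, as it is for $c=-2$?
\item[2)] Does Proposition \ref{verlinde} have an analogue in other
types? The proof of Lemma \ref{inV} uses the fact that the weights of
the vector representation of $sl_N$ form a chain.
\end{enumerate}

\end{document}
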